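\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\e}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bxi}{\boldsymbol{\xi}}

\title[The Piatetski-Shapiro prime number theorem]{The Piatetski-Shapiro prime number theorem\\ for exponents less than $7/6$}
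\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11N05, Secondary: 11L07, 11L20}
\keywords{Piatetski-Shapiro primes, exponential sums, van der Corput's method, geometry of numbers}

\begin{document}

\begin{abstract}
For $c>1$, let $\pi_c(x)$ be the number of $n\le x$ for which $\lfloor n^c\rfloor$ is prime. We show that $\pi_c(x)$ is asymptotic to $x/(c\log x)$ for every $1<c<7/6$. This was proved for $c<1.16117\ldots$ by Rivat and Sargos in 2001, and their range has since been extended only to $c<1.1612\ldots$. We also obtain cancellation of the M\"obius function along $\lfloor n^c\rfloor$ for $1<c<7/6$. The new ingredient is a fifth derivative test for exponential sums over planar lattices with a homogeneous phase, whose exponent is twice the classical one-dimensional exponent.
\end{abstract}

\maketitle

\section{Introduction}

For a real number $c>1$, let $\pi_c(x)$ denote the number of positive integers $n\le x$ such that $\lfloor n^c\rfloor$ is prime. It is conjectured that
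\begin{equation}\label{eq:PNT}
\pi_c(x)=(1+o(1))\frac{x}{c\log x}\qquad(x\to\infty)
\end{equation}
for every $1<c<2$. Piatetski-Shapiro \cite{PS} proved \eqref{eq:PNT} for $c<12/11$. Among the later extensions are $c<755/662$ by Heath-Brown \cite{HB83}, $c<39/34$ by Kolesnik \cite{Ko}, and $c<15/13$ by Liu and Rivat \cite{LR}. In 2001, Rivat and Sargos \cite{RiS} reached $c<2817/2426=1.16117\ldots$. The best range so far is $c<10318869/8886224=1.1612\ldots$, due to Guo, Guo and Lu \cite{GGL}, who also give the full history. A lower bound of the expected order was obtained for $c<7/6$ by Rivat \cite{Ri} in 1992, and later in larger ranges, such as $c<243/205$ by Rivat and Wu \cite{RW}. These lower bounds come from sieve methods and do not give \eqref{eq:PNT}.

The exponent $7/6$ is also the limit that Heath-Brown's Type~II estimate imposes on the decomposition used by Rivat and Sargos; see \cite[Section~3.1]{GGL}. It has been an open problem to reach this limit, and we do so in the following theorem. Here $\Lambda$ is the von Mangoldt function and $\mu$ is the M\"obius function.

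\begin{theorem}\label{thm:main}
Let $1<c<7/6$ and $g\in\{\Lambda,\mu\}$. There exists $\eta=\eta(c)>0$ such that
\[
\sum_{n\le x}g(\lfloor n^c\rfloor)=\frac1c\sum_{m\le x^c}g(m)m^{1/c-1}+O_c(x^{1-\eta}).
\]
\end{theorem}

The proof is given in Section~\ref{sec:proof}. The theorem has the following consequence.

\begin{corollary}\label{cor:PNT}
For every $1<c<7/6$, the formula \eqref{eq:PNT} holds. More precisely, for some $C>0$,
\[
\pi_c(x)=\frac1c\int_2^x\frac{dt}{\log t}+O_c\bigl(xe^{-C\sqrt{\log x}}\bigr),\qquad
\sum_{n\le x}\mu(\lfloor n^c\rfloor)\ll_c xe^{-C\sqrt{\log x}}.
\]
\end{corollary}

Indeed, by the prime number theorem, the right-hand side in Theorem~\ref{thm:main} is $x$ for $g=\Lambda$ and $0$ for $g=\mu$, up to an error of the stated form. Proper prime powers contribute $O(x^{c/2}\log^2x)$, and partial summation removes the logarithmic weight. The conjecture remains open for $7/6\le c<2$, and we do not enlarge the range in which $\pi_c(x)$ is known to be unbounded.

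We next describe the method. Put $\gamma=1/c$ and $\sigma=1-\gamma$. One has to estimate the sums
\[
\sum_{h}\Bigl|\sum_a\sum_b\alpha(a)\beta(b)\,\e\bigl(h(ab)^\gamma\bigr)\Bigr|,
\]
where $ab$ has size $X$ and $h$ runs up to about $X^\sigma$. For $\sigma<1/7$, known estimates cover every case needed except one, in which $\alpha$ is smooth and $a$ lies between $X^{2/7}$ and $X^{1/3}$. This is the Type~I$'$ sum of \cite{RiS}. The Cauchy--Schwarz inequality and Poisson summation turn it into sums over the pairs $(a,a')$ for which $a'/a$ is close to $(h/h')^c$. Rivat and Sargos approximate this slope by a rational number, arrange the pairs on lines, and apply a one-dimensional estimate on each line. We follow their reduction, but we keep the pairs together as a piece of a planar lattice.

Suppose that this piece has $L^2$ points and the phase has size $T$. Saving a factor $(L^5/T)^\kappa$ handles the critical case $a\approx X^{1/3}$ when $15\sigma-2<\kappa(1+9\sigma)$. The classical fifth derivative test has $\kappa=1/30$. The exponent $7/192$ of Sargos \cite{Sa} corresponds to $c<2817/2426$, while $c<7/6$ requires $\kappa\ge1/16$. In Lemma~\ref{lem:fifth} we obtain $\kappa=1/15$.

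This is the exponent that van der Corput's method formally predicts in two dimensions. The well-known difficulty is that the Hessian of the differenced phase may vanish; see \cite[Chapter~6]{GK}. Differencing along fixed directions, as in M\"uller \cite{Mu}, gives a smaller exponent. We difference in all directions and reduce to a lattice point count, as in Birch \cite{Bi}. Our phase is homogeneous, so moving along a ray multiplies the matrix in this count by a scalar. On average over the scalar, the count has the optimal size up to the condition number of the matrix, and that loss is affordable. Averages of such counts over a scalar appear, in a different setting, in the work of G\"otze \cite{Go} on quadratic forms.

\begin{notation}
From now on $c\in(1,7/6)$ is fixed, and
\[
\gamma=1/c,\qquad \sigma=1-\gamma<1/7,\qquad \rho=1/\sigma>7.
\]
We write $\e(t)=e^{2\pi it}$, $\psi(t)=t-\lfloor t\rfloor-1/2$ and $t_+=\max\{t,0\}$. The symbol $m\sim M$ means $M\le m<2M$. Implied constants may depend on $c$, on an arbitrarily small $\epsilon>0$, and on other quantities declared to be fixed. Bold letters are vectors in $\R^2$, $\partial_{\br}=\br\cdot\nabla$, and $\|M\|$ is the operator norm of a matrix $M$. We fix a smooth function $\chi\ge0$, supported in $[1/2,2]$, with $\sum_{j\in\mathbb Z}\chi(2^jt)=1$ for $t>0$.
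\end{notation}

\section{Preparations}

We first collect the known results that we use.

\begin{lemma}[Vaaler]\label{lem:Vaaler}
For every $J\ge1$ there are coefficients $a_h\ll1/|h|$ and $b_h\ll1/J$ such that, for all real $t$,
\[
\Bigl|\psi(t)-\sum_{0<|h|\le J}a_h\e(ht)\Bigr|\le\sum_{|h|\le J}b_h\e(ht).
\]
\end{lemma}

\begin{proof}
See \cite{Va} or \cite[Theorem~A.6]{GK}.
\end{proof}

\begin{lemma}[Fouvry and Iwaniec]\label{lem:FI}
Fix $C\ge2$, and let $H,A\ge1$ and $\Delta>0$. The number of integers $h,h'\in[H/C,CH]$ and $a,a'\in[A/C,CA]$ with
\[
|ha^\gamma-h'a'^\gamma|\le\Delta HA^\gamma
\]
is $O(HA\log(2HA)+\Delta H^2A^2)$.
\end{lemma}

\begin{proof}
For dyadic ranges this is \cite[Lemma~1]{FI}. The general case follows, because the number of close pairs between two finite multisets of reals is at most a constant times the total number of close pairs within each of them.
\end{proof}

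\begin{lemma}[Robert and Sargos]\label{lem:RS}
For $H,A,B\ge1$ and $T>1$,
\[
\sum_{h\sim H}\sum_{b\sim B}\max_I\Bigl|\sum_{a\in I}\e\Bigl(T\frac hH\Bigl(\frac{ab}{AB}\Bigr)^\gamma\Bigr)\Bigr|
\ll(HAB)^{1+\epsilon}\Bigl(\Bigl(\frac{T}{HBA^2}\Bigr)^{1/4}+\frac1{A^{1/2}}+\frac1T\Bigr),
\]
where $I$ runs over the subintervals of $[A,2A)$.
\end{lemma}

\begin{proof}
This is a special case of \cite[Theorem~3]{RoS}.
\end{proof}

\begin{lemma}[Heath-Brown's identity \cite{HB82}]\label{lem:HB}
Let $z\ge1$, let $\mu_z$ be the restriction of $\mu$ to $[1,z]$, and put
\[
E=\sum_{j=1}^4(-1)^{j-1}\binom4j\mu_z^{*j}*1^{*(j-1)},
\]
where $*$ is Dirichlet convolution. For $m\le z^4$ we have $\mu(m)=E(m)$ and $\Lambda(m)=(E*\log)(m)$.
\end{lemma}

\begin{proof}
The function $1*(\mu-\mu_z)$ vanishes on $[1,z]$, so its fourth convolution power vanishes on $[1,z^4]$. Expand this power and convolve with $\mu$ or $\Lambda$.
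\end{proof}

\begin{lemma}\label{lem:Poisson}
Fix a real function $\phi\in C_c^\infty(0,\infty)$. For $B\ge1$ put
\[
K(t)=\sum_b\phi(b/B)\,\e\bigl(t(b/B)^\gamma\bigr).
\]
There is a function $\phi_1\in C_c^\infty(0,\infty)$, depending only on $\phi$ and $\gamma$, such that for $t>0$,
\[
K(t)=\frac{B}{t^{1/2}}\sum_{k\ge1}\phi_1\Bigl(\frac{kB}t\Bigr)\e\bigl(\sigma\gamma^{\rho-1}t^\rho(kB)^{1-\rho}\bigr)+O\Bigl(1+\frac B{(1+t)^2}\Bigr).
\]
In particular, $K(t)\ll|t|^{1/2}+B(1+|t|)^{-2}$ for all real $t$.
\end{lemma}

\begin{proof}
Poisson summation gives $K(t)=B\sum_k\int\phi(u)\e(tu^\gamma-kBu)\,du$. Let $C$ be a large constant. If $kB\notin[t/C,Ct]$, the integral is $O((1+t+|k|B)^{-2})$ by integration by parts. There remain $O(t/B)$ values of $k$, and none unless $t\gg1$. For these, stationary phase \cite[Theorem~7.7.5]{Ho} at $u=(\gamma t/kB)^\rho$ evaluates the integral with error $O(t^{-3/2})$ and gives the stated terms.
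\end{proof}

We next recall some elementary facts on lattices. Let $\Gamma\subset\R^2$ be a lattice of covolume $1$. Let $Z=Z(\Gamma)$ be the least number $Z\ge1$ such that every non-zero vector of $\Gamma$ has length at least $1/Z$. The dual lattice $\Gamma^*$ is the rotation of $\Gamma$ by a right angle, so the following statements apply to both.
\begin{itemize}
\item[(L1)] A rectangle with sides $u$ and $v$ contains $O((1+Zu)(1+Zv))$ lattice points. Hence $O(Z^2u^2)$ non-zero lattice vectors have length at most $u$.
\item[(L2)] If a convex body symmetric about the origin contains two linearly independent lattice vectors, then the number of its lattice points is at most a constant times its area.
\item[(L3)] There are $O(u^2+Zu)$ non-zero lattice vectors of length at most $u$. Hence any disc of radius $u\ge Z$ contains $O(u^2)$ lattice points.
\end{itemize}
Here (L1) is a packing argument, (L2) follows from Pick's theorem, and (L3) follows from (L2) by treating the collinear case separately.

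For a function $a$ on $\R^2$, put $D_{\br}a(\bx)=a(\bx+\br)\overline{a(\bx)}$.

\begin{lemma}[van der Corput's inequality]\label{lem:vdC}
Let $a$ be supported in a disc of radius $R\ge Z(\Gamma)$, and let $1\le U\le R$. Then
\[
\Bigl|\sum_{\bn\in\Gamma}a(\bn)\Bigr|^2\ll\frac{R^2}{U^2}\sum_{\br\in\Gamma,\ |\br|\le U}\Bigl|\sum_{\bn\in\Gamma}D_{\br}a(\bn)\Bigr|.
\]
\end{lemma}

\begin{proof}
By averaging, some disc of diameter $U$ contains a set $\mathcal D$ of at least $\pi U^2/4$ lattice points. Write $\#\mathcal D\sum_{\bn}a(\bn)=\sum_{\bn}\sum_{\mathbf d\in\mathcal D}a(\bn+\mathbf d)$. By (L3), only $O(R^2)$ vectors $\bn$ contribute to the right-hand side. Apply the Cauchy--Schwarz inequality in $\bn$.
\end{proof}

\section{Lemmas}

In this section we prove the two-dimensional fifth derivative test, and we study the lattices to which it will be applied. We begin with a count averaged over dilations.

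\begin{lemma}\label{lem:count}
Let $\Gamma$ have covolume $1$, let $Z=Z(\Gamma)$, and let $R\ge2Z$. For a non-zero real $2\times2$ matrix $M$, put
\[
\cN(M)=\#\{(\br,\bxi)\in\Gamma\times\Gamma^*:|\br|\le R,\ |M\br-\bxi|\le1/R\}
\]
and $\cL=\log(R+\|M\|)$. Then
\begin{equation}\label{eq:count1}
\int_1^2\cN(tM)\,dt\ll Z^2\cL\,(R+\|M\|^{-1}).
\end{equation}
If $\det M\ne0$, then also
\begin{equation}\label{eq:count2}
\int_1^2\cN(tM)\,dt\ll Z^2\cL^2\,\frac{(\|M\|+R^{-1})^2}{|\det M|}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\br$. By (L1), there are $O(1+Z|M\br|)$ vectors $\bxi$ within distance $1/R$ of the segment $\{tM\br:1\le t\le2\}$. Each is counted for a set of $t$ of measure $O((1+R|M\br|)^{-1})$. Thus $\br$ contributes
\[
\ll Z/R+(1+R|M\br|)^{-1}.
\]
There is a unit vector $\mathbf v$ with $|M\br|\ge\|M\||\br\cdot\mathbf v|$ for all $\br$. For each integer $j\ge0$, the strip $j/Z\le|\br\cdot\mathbf v|<(j+1)/Z$ contains $O(ZR)$ of our vectors $\br$, and there are $O(R^2)$ of them in all. The integral is therefore
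\[
\ll ZR+ZR\sum_{1\le j\le ZR}\frac{Z}{R\|M\|j},
\]
which gives \eqref{eq:count1}.

We turn to \eqref{eq:count2}. The singular values of $M$ are $\|M\|$ and $m=|\det M|/\|M\|\le\|M\|$. By (L1), the pairs with $\bxi=0$ contribute
\[
\ll\Bigl(1+\frac Z{R\|M\|}\Bigr)\Bigl(1+\frac Z{Rm}\Bigr)\le Z^2\frac{(\|M\|+R^{-1})^2}{|\det M|}.
\]
Suppose that $(\br,\bxi)$ with $\bxi\ne0$ is counted for some $t$. Since $|\bxi|\ge1/Z\ge2/R$, we have $|\bxi|/4\le|M\br|\le3|\bxi|/2$. We may therefore divide these pairs into $O(\cL)$ classes $U\le|\bxi|<2U$ with $1/Z\le U\le4\|M\|R$. Each pair in such a class is counted for a set of $t$ of measure $O(1/(RU))$. It suffices to show that a class contains
\begin{equation}\label{eq:pairs}
\ll Z^2\cL\,RU\,\|M\|^2/|\det M|
\end{equation}
pairs. Note that $\|M\|^2/|\det M|\ge1$.

Every pair in the class satisfies $\br\in P(\bxi)$ and $\bxi\in P^*(\br)$, where
\begin{align*}
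P(\bxi)&=\{\bx:|M\bx|\le3U,\ \dist(M\bx,\R\bxi)\le1/R\},\\
P^*(\br)&=\{\bx:|\bx|\le2U,\ \dist(\bx,\R M\br)\le1/R\}.
\end{align*}
These are symmetric convex bodies of areas $O(U/(R|\det M|))$ and $O(U/R)$. They depend only on the lines $\R\bxi$ and $\R\br$, respectively.

First consider the pairs for which $P(\bxi)$ contains two linearly independent vectors of $\Gamma$. By (L1) and (L2), their number is
\[
\ll Z^2U^2\cdot\frac U{R|\det M|}\ll Z^2RU\frac{\|M\|^2}{|\det M|}.
\]
Next, by (L2) and (L3), there are $O(R^2\cdot U/R)=O(RU)$ pairs for which $P^*(\br)$ contains two linearly independent vectors of $\Gamma^*$.

Among the remaining pairs, each of the lines $\R\br$ and $\R\bxi$ determines the other. A line with primitive vector $\br_0$ carries at most $2R/|\br_0|$ of the vectors $\br$, and similarly for $\bxi$. By the Cauchy--Schwarz inequality and (L1), the number of remaining pairs is
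\[
\ll\Bigl(\sum_{0<|\br_0|\le R}\frac{R^2}{|\br_0|^2}\Bigr)^{1/2}\Bigl(\sum_{0<|\bxi_0|\le2U}\frac{U^2}{|\bxi_0|^2}\Bigr)^{1/2}\ll Z^2\cL\,RU.
\]
This proves \eqref{eq:pairs}.
\end{proof}

For a smooth real function $f(x,y)$, we define the Hankel matrix
\[
\cH_f=\begin{pmatrix}f_{xxxx}&f_{xxxy}&f_{xxyy}\\ f_{xxxy}&f_{xxyy}&f_{xyyy}\\ f_{xxyy}&f_{xyyy}&f_{yyyy}\end{pmatrix}.
\]

\begin{lemma}\label{lem:Hankel}
Suppose that $\|\cH_f(\bz)\|\ll1$ and $|\det\cH_f(\bz)|\gg1$. Let $N(\br_1,\br_2)$ be the Hessian matrix of $\partial_{\br_1}\partial_{\br_2}f$ at $\bz$. Then
\[
\|N(\br_1,\br_2)\|\asymp|\br_1||\br_2|.
\]
Moreover, for every $\br_1\ne0$ there is a union $\mathcal C$ of at most two lines through the origin such that
\[
|\det N(\br_1,\br_2)|\gg|\br_1|^2\dist(\br_2,\mathcal C)^2\qquad\text{for all }\br_2\in\R^2.
\]
\end{lemma}

\begin{proof}
Write $\br_i=(x_i,y_i)$. The vector $(N_{11},N_{12},N_{22})$ is the image under $\cH_f(\bz)$ of $(x_1x_2,\,x_1y_2+x_2y_1,\,y_1y_2)$, whose length is $\asymp|\br_1||\br_2|$. This proves the first claim.

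For the second, we may assume that $|\br_1|=1$. Consider the quadratic form $q(\br)=\det N(\br_1,\br)$. The trace of $N(\br_1,\br)$ is linear in $\br$, so it vanishes at some unit vector $\br$. For this vector, $|q(\br)|=\|N(\br_1,\br)\|^2\gg1$. Thus $q=q_0\ell_1\ell_2$, where $\ell_1,\ell_2$ are complex linear forms of norm $1$ and $|q_0|\gg1$. Either the real or the imaginary part of $\ell_i$ has norm at least $1/\sqrt2$. Take $\mathcal C$ to be the union of the kernels of these two real forms.
\end{proof}

\begin{lemma}[Fifth derivative test]\label{lem:fifth}
Fix $C\ge2$ and a real number $\nu\ne4$, and put $\cK=[1/C,C]^2$ and $\cK'=[1/(2C),2C]^2$. Let $f\colon\cK'\to\R$ be smooth and homogeneous of degree $\nu$. Suppose that its partial derivatives of order at most $6$ are $O(1)$, and that $|\det\cH_f|\gg1$ on $\cK$. Let $w\colon\R^2\to\mathbb C$ be supported in $\cK$, with Lipschitz constant $O(1)$. If $L\ge2$ and $L^{25/8}\le T\le L^5$, then for every lattice $\Gamma$ of covolume $1$,
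\[
\sum_{\bn\in\Gamma}w(\bn/L)\,\e\bigl(Tf(\bn/L)\bigr)\ll Z(\Gamma)\,L^2\Bigl(\frac T{L^5}\Bigr)^{1/15}\log L.
\]
\end{lemma}

\begin{proof}
Put
\[
V=(L^5/T)^{1/15},\qquad R=V^4,\qquad \lambda=T/L^4,\qquad Z=Z(\Gamma),\qquad\cL=\log L.
\]
The hypothesis on $T$ says that $1\le V^8\le L$, so $V^{-7}\le\lambda=LV^{-15}\le L$. The sum has $O(L^2+ZL)$ terms by (L3). We may therefore assume that $V/Z$ exceeds a large constant. Write $F(\bx)=Tf(\bx/L)$.

\emph{Step 1: localization.} Fix a smooth function $W\ge0$, supported in the unit disc, with integral $1$. For $\bz\in\cK$, put
\[
a(\bx)=W\Bigl(\frac{\bx-L\bz}R\Bigr)\e(F(\bx)),\qquad s(\bz)=\frac1{R^2}\Bigl|\sum_{\bn\in\Gamma}a(\bn)\Bigr|.
\]
Insert $1=(L/R)^2\int W((\bn-L\bz)/R)\,d\bz$ into the sum to be estimated, and replace $w(\bn/L)$ by $w(\bz)$. The error is $O(RL)=O(L^2/V)$. So it is enough to prove that $\int_{\cK}s(\bz)\,d\bz\ll Z\cL/V$.

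Fix $\bz_0\in\cK$. For a function $G$ on $\cK$, let $\langle G\rangle$ be the integral of $G(u\bz_0)$ over those $u>0$ for which $u\bz_0\in\cK$. By polar coordinates, it suffices to show, uniformly in $\bz_0$, that
\begin{equation}\label{eq:ray}
\langle s\rangle\ll Z\cL/V.
\end{equation}

\emph{Step 2: differencing.} Define $s_{\br_1}(\bz)$ and $s_{\br_1,\br_2}(\bz)$ like $s(\bz)$, with $a$ replaced by $D_{\br_1}a$ and $D_{\br_2}D_{\br_1}a$. All these quantities are $O(1)$. Below, the vectors $\br_i$ lie in $\Gamma$. Lemma~\ref{lem:vdC} gives
\begin{equation}\label{eq:diff}
s^2\ll\frac1{V^2}\sum_{|\br_1|\le V}s_{\br_1},\qquad s_{\br_1}^2\ll\frac1{V^4}\sum_{|\br_2|\le V^2}s_{\br_1,\br_2}.
\end{equation}
Fix non-zero $\br_1,\br_2$ in these ranges. Let $M=M(\bz)$ be the Hessian matrix of $\partial_{\br_1}\partial_{\br_2}F$ at $L\bz$. In the notation of Lemma~\ref{lem:Hankel}, $M=\lambda N(\br_1,\br_2)$. We claim that
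\begin{equation}\label{eq:Weyl}
s_{\br_1,\br_2}^2\ll R^{-2}\cN(M).
\end{equation}

Expanding the square gives
\[
R^4s_{\br_1,\br_2}^2=\sum_{|\br_3|\le2R}\ \sum_{\bn\in\Gamma}D_{\br_3}D_{\br_2}D_{\br_1}a(\bn).
\]
The phase of the inner sum is
\[
\Phi(\bx)=\int_{[0,1]^3}(\partial_{\br_1}\partial_{\br_2}\partial_{\br_3}F)(\bx+t_1\br_1+t_2\br_2+t_3\br_3)\,dt_1dt_2dt_3.
\]
The fifth derivatives of $F$ are $O(V^{-15})$, its sixth derivatives are $O(V^{-15}/L)$, and $|\br_1||\br_2||\br_3|\ll V^7$. Hence, for $|\bx-L\bz|\le R$, the derivatives of $\Phi(\bx)-M\br_3\cdot\bx$ of order $j$ are $O(R^{-j})$ for $j=1,2,3$. We can thus write
\[
D_{\br_3}D_{\br_2}D_{\br_1}a(\bx)=\Psi\Bigl(\frac{\bx-L\bz}R\Bigr)\e(M\br_3\cdot\bx),
\]
where $\Psi$ is smooth, is supported in the unit disc, and has bounded $C^3$ norm. By Poisson summation,
\[
s_{\br_1,\br_2}^2\ll\frac1{R^2}\sum_{|\br_3|\le2R}\ \sum_{\bxi\in\Gamma^*}(1+R|M\br_3-\bxi|)^{-3}.
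\]
The points $(\br/R,\,R(M\br-\bxi))$ with $(\br,\bxi)\in\Gamma\times\Gamma^*$ form a subgroup of $\R^4$. Taking differences shows that any cube of side $1/2$ contains at most $\cN(M)$ of them. Summing over cubes gives \eqref{eq:Weyl}.

\emph{Step 3: averaging along the ray.} By homogeneity, $M(u\bz_0)=u^{\nu-4}M(\bz_0)$. Since $\nu\ne4$, the substitution $t=u^{\nu-4}$ bounds $\langle\cN(M)\rangle$ by $O(1)$ integrals of the kind in Lemma~\ref{lem:count}. Let $\mathcal C$ be given by Lemma~\ref{lem:Hankel} for $\bz_0$ and $\br_1$, and put $d=\dist(\br_2,\mathcal C)$. Since $\lambda\ge V^{-7}$, the matrix $M=M(\bz_0)$ satisfies
\[
\|M\|+R^{-1}\ll\lambda V^3,\qquad|\det M|\gg\lambda^2|\br_1|^2d^2,\qquad R+\|M\|^{-1}\ll\frac{V^7}{|\br_1||\br_2|}.
\]
By \eqref{eq:Weyl}, $\langle s_{\br_1,\br_2}\rangle\ll V^{-4}\langle\cN(M)\rangle^{1/2}$. Hence \eqref{eq:count2} and \eqref{eq:count1} yield
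\begin{equation}\label{eq:twobounds}
\langle s_{\br_1,\br_2}\rangle\ll Z\cL\min\Bigl\{\frac1{V|\br_1|d},\ \frac1{(V|\br_1||\br_2|)^{1/2}}\Bigr\}.
\end{equation}

We use the first bound when $d\ge1$. By (L1), for each integer $1\le j\le V^2$ there are $O(Z^2V^2)$ vectors $\br_2$ with $j\le d<j+1$. We use the second bound when $d<1$. There are $O(Z^2u)$ such non-zero vectors with $|\br_2|\le u$, so the sum of $|\br_2|^{-1/2}$ over them is $O(Z^2V)$. Including the term $\br_2=0$, we obtain
\[
\sum_{|\br_2|\le V^2}\langle s_{\br_1,\br_2}\rangle\ll1+Z^3\cL^2\frac V{|\br_1|}+Z^3\cL\Bigl(\frac V{|\br_1|}\Bigr)^{1/2}\ll Z^3\cL^2\frac V{|\br_1|}.
\]
By \eqref{eq:diff}, it follows that $\langle s_{\br_1}\rangle\ll Z^{3/2}\cL V^{-3/2}|\br_1|^{-1/2}$ for $\br_1\ne0$. Since $Z\le V$, (L3) gives $\sum_{0<|\br_1|\le V}|\br_1|^{-1/2}\ll V^{3/2}$. Using \eqref{eq:diff} once more, we get $\langle s^2\rangle\ll Z^{3/2}\cL V^{-2}$, which implies \eqref{eq:ray}.
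\end{proof}

The next two lemmas concern the phases and lattices that arise in our problem.

\begin{lemma}\label{lem:phase}
Fix $C\ge2$. For all sufficiently small $\Delta>0$, the function
\[
f_\Delta(x,y)=\Bigl(\frac{x^\gamma-(x-\Delta y)^\gamma}{\gamma\Delta}\Bigr)^\rho
\]
satisfies the hypotheses of Lemma~\ref{lem:fifth} with $\nu=\rho-1$, uniformly in $\Delta$.
\end{lemma}

\begin{proof}
The function is homogeneous of degree $\gamma\rho=\rho-1>6$. The expression in parentheses equals $y\int_0^1(x-t\Delta y)^{-\sigma}dt$. So as $\Delta\to0$, the function $f_\Delta$ and all its derivatives converge uniformly on $\cK'$ to those of $f_0(x,y)=y^\rho/x$. At $(1,1)$ we have
\[
\partial_x^{4-j}\partial_y^jf_0=(-1)^j(4-j)!\,\rho(\rho-1)\cdots(\rho-j+1)\qquad(0\le j\le4).
\]
Expanding the determinant and rescaling $x$ and $y$, we find
\[
\det\cH_{f_0}(x,y)=4\rho^2(\rho-1)(\rho-3)(\rho-4)^2\,x^{-9}y^{3\rho-6}.
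\]
This does not vanish, since $\rho>7$.
\end{proof}

For $\vartheta,\Delta>0$, define the following lattice of covolume $1$:
\[
\Gamma(\vartheta,\Delta)=\bigl\{\bigl((\vartheta\Delta)^{1/2}a,\ (\vartheta\Delta)^{-1/2}(\vartheta a-a')\bigr):a,a'\in\mathbb Z\bigr\}.
\]

\begin{lemma}\label{lem:skew}
For $H\ge1$ and $0<\Delta\le1$,
\[
\sum_{h,h'\sim H}Z\bigl(\Gamma((h/h')^c,\Delta)\bigr)\ll H^2+H\Delta^{-1/2}\log^2(2H/\Delta).
\]
\end{lemma}

\begin{proof}
Put $\vartheta=(h/h')^c\asymp1$. Suppose that $Z(\Gamma(\vartheta,\Delta))\ge Z_0$, where $Z_0$ exceeds a large constant. Then there are integers $q\ge0$ and $q'$, not both zero, with
\[
q\ll\Delta^{-1/2}/Z_0,\qquad|\vartheta q-q'|\ll\Delta^{1/2}/Z_0.
\]
The second inequality forces $q\ge1$ and $q'\asymp q$. The first then gives $Z_0\ll\Delta^{-1/2}$. If $q\sim U$, then
\[
|hq^\gamma-h'q'^\gamma|\ll HU^\gamma\cdot\frac{\Delta^{1/2}}{Z_0U}.
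\]
By Lemma~\ref{lem:FI}, this happens for $O(HU\log(2HU)+H^2U\Delta^{1/2}/Z_0)$ pairs $(h,h')$. Summing over dyadic $U\ll\Delta^{-1/2}/Z_0$, we get
\[
\ll H\Delta^{-1/2}Z_0^{-1}\log(2H/\Delta)+H^2Z_0^{-2}
\]
pairs. Multiply by $Z_0$ and sum over dyadic $Z_0$.
\end{proof}

\section{Key Propositions}

We now estimate the trilinear sums. Put
\[
\delta=\min\{10^{-4},\,(1/7-\sigma)/11\}.
\]
Let $A,B\ge1$, let $X=AB$ be large, and put $\cL=\log X$. Let $1\le H\le X^{\sigma+\delta}$ and $T=HX^\gamma$. Then
\begin{equation}\label{eq:sizes}
H\le X^{1/7-10\delta},\qquad X^{6/7}\le T\le X^{1+\delta}.
\end{equation}
Let $\alpha$ and $\beta$ be bounded by $1$ in modulus and supported in $[2^{-8}A,2^8A]$ and $[2^{-8}B,2^8B]$, respectively. Define
\[
S=\sum_{h\sim H}\Bigl|\sum_a\sum_b\alpha(a)\beta(b)\,\e\bigl(h(ab)^\gamma\bigr)\Bigr|.
\]
We call $\alpha$ \emph{regular} if it is defined on $\R$, is supported in $[A/2,2A]$, and has Lipschitz constant at most $1/A$.

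Both cases of the first proposition are known in substance: (i) comes from \cite{RoS}, and (ii) is Heath-Brown's Type~II estimate \cite{HB83}. We include the proof because we shall reuse part of it.

\begin{proposition}\label{prop:known}
We have $S\ll X^{1-4\delta}$ in each of the following cases:
\begin{itemize}
\item[(i)] $\alpha$ is regular and $A\ge X^{3/7}$;
\item[(ii)] $X^{1/7}\le A\le X^{2/7}$.
\end{itemize}
\end{proposition}

\begin{proof}
In case (i), partial summation and Lemma~\ref{lem:RS} give
\[
S\ll X^{1+\epsilon}H\bigl((X^\sigma A)^{-1/4}+A^{-1/2}+T^{-1}\bigr).
\]
Here $H(X^\sigma A)^{-1/4}\le X^{\delta-3(1/7-\sigma)/4}\le X^{-7\delta}$, and $H(A^{-1/2}+T^{-1})\ll X^{-1/14}$. This proves (i).

For (ii), we first work in the larger range $X^{1/7}\le A\le X^{1/3}$. Put $Q=AX^{-1/7}\ge1$ and $u=ha^\gamma/(HA^\gamma)\asymp1$. For suitable $\epsilon_h$ of modulus $1$,
\[
S=Q\int\sum_b\beta(b)\sum_{\substack{h,a\\ \xi\le u<\xi+1/Q}}\epsilon_h\alpha(a)\,\e\bigl(Tu(b/B)^\gamma\bigr)\,d\xi,
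\]
where $\xi$ runs over a bounded interval. Fix $\phi\in C_c^\infty(0,\infty)$ with $\phi\ge0$ and $\phi=1$ on $[2^{-8},2^8]$. The Cauchy--Schwarz inequality in $\xi$ and $b$ gives $S^2\ll BQ\,\Sigma=X^{6/7}\Sigma$, where
\begin{equation}\label{eq:Sigma}
\Sigma=\sum_{h,h'\sim H}\sum_{a,a'}\epsilon_h\overline{\epsilon_{h'}}\alpha(a)\overline{\alpha(a')}\,(1-Q|v|)_+\,K(Tv),\qquad v=\frac{ha^\gamma-h'a'^\gamma}{HA^\gamma},
\end{equation}
and $K$ is as in Lemma~\ref{lem:Poisson}. It therefore suffices to prove
\begin{equation}\label{eq:goal}
\Sigma\ll X^{8/7-8\delta}.
\end{equation}

Since $T\ge HA$, Lemma~\ref{lem:FI} and a dyadic subdivision give
\begin{equation}\label{eq:diag}
\sum_{h,h',a,a'}\bigl(1+B(1+T|v|)^{-2}\bigr)\ll H^2A^2+BHA\cL\ll X^{8/7-9\delta}.
\end{equation}
Hence, by Lemmas~\ref{lem:FI} and~\ref{lem:Poisson}, for every $\Delta\ge1/A$,
\begin{equation}\label{eq:trivial}
\sum_{\substack{h,h',a,a'\\|v|\le\Delta}}|K(Tv)|\ll X^{8/7-9\delta}+H^2A^2\Delta^{3/2}T^{1/2}\cL.
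\end{equation}
Taking $\Delta=1/Q$, we obtain
\begin{equation}\label{eq:typeII}
\Sigma\ll X^{8/7-9\delta}+H^2A^{1/2}X^{5/7+\delta}.
\end{equation}
If $A\le X^{2/7}$, then \eqref{eq:goal} follows from \eqref{eq:sizes}.
\end{proof}

The second proposition is the new Type~I$'$ estimate.

\begin{proposition}\label{prop:new}
If $\alpha$ is regular and $X^{2/7}\le A\le X^{1/3}$, then $S\ll X^{1-4\delta}$.
\end{proposition}

\begin{proof}
We prove \eqref{eq:goal} for the sum \eqref{eq:Sigma}. If $H\le X^{1/10}$, the last term of \eqref{eq:typeII} is at most $X^{227/210+\delta}$, which is admissible. So assume that $H>X^{1/10}$. Then $T>X^{67/70}$.

Interchanging $(h,a)$ and $(h',a')$ changes the sign of $v$ and conjugates the summand. So it suffices to treat $v\ge0$. For $v>0$ we insert the partition of unity $\sum_\Delta\chi(v/\Delta)$, where $\Delta$ runs over the integral powers of $2$. The terms with $v=0$ or $\Delta<X^{-3/14}$ have $v\le2X^{-3/14}$. By \eqref{eq:trivial}, they contribute $O(X^{8/7-9\delta}+X^{95/84})$, which is admissible. Thus there remain $O(\cL)$ values of $\Delta$, with
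\begin{equation}\label{eq:Delta}
X^{-3/14}\le\Delta\le2/Q=2X^{1/7}/A\le2X^{-1/7}.
\end{equation}

We insert the formula of Lemma~\ref{lem:Poisson} for $K(Tv)$. Its error terms are admissible by \eqref{eq:diag}. For a given $\Delta$, the main terms contribute at most
\begin{equation}\label{eq:SigmaDelta}
\Sigma_\Delta=\frac B{(T\Delta)^{1/2}}\sum_{\substack{k\ge1\\k\asymp T\Delta/B}}\ \sum_{h,h'\sim H}|E(k,h,h')|,
\end{equation}
where
\begin{gather*}
E(k,h,h')=\sum_{a,a'}\omega(a,a')\,\e\bigl(\sigma\gamma^{\rho-1}(Tv)^\rho(kB)^{1-\rho}\bigr),\\
\omega(a,a')=\alpha(a)\overline{\alpha(a')}\,\chi\Bigl(\frac v\Delta\Bigr)\Bigl(\frac\Delta v\Bigr)^{1/2}(1-Qv)_+\,\phi_1\Bigl(\frac{kB}{Tv}\Bigr).
\end{gather*}

Fix $k,h,h'$. Put $\vartheta=(h/h')^c$ and $L=A(\vartheta\Delta)^{1/2}$, and introduce coordinates $(x,y)$ by
\[
a=Ax,\qquad a'=\vartheta A(x-\Delta y).
\]
As $(a,a')$ runs over $\mathbb Z^2$, the vector $\bn=L(x,y)$ runs over $\Gamma(\vartheta,\Delta)$. Since $h'\vartheta^\gamma=h$, we have
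\[
v=\frac hH\bigl(x^\gamma-(x-\Delta y)^\gamma\bigr).
\]
On the support of $\omega$ we have $x\asymp1$, $x-\Delta y\asymp1$ and $v\asymp\Delta$, and hence $y\asymp1$. So $w(x,y)=\omega(a,a')$ is supported in a fixed square $[1/C,C]^2$. Its Lipschitz constant is $O(1)$, because $\alpha$ is regular, $v/\Delta$ has bounded derivatives on that square, $Q\Delta\le2$ and $kB\asymp T\Delta$. Therefore
\[
E(k,h,h')=\sum_{\bn\in\Gamma(\vartheta,\Delta)}w(\bn/L)\,\e\bigl(T_1f_\Delta(\bn/L)\bigr),
\]
where
\[
T_1=\sigma\gamma^{\rho-1}(\gamma T\Delta h/H)^\rho(kB)^{1-\rho}\asymp T\Delta.
\]

By \eqref{eq:Delta} and the bounds on $A$ and $T$, we have $L\gg X^{5/28}$ and
\begin{align*}
T_1/L^5&\asymp TA^{-5}\Delta^{-3/2}\ll X^{-3/28+\delta},\\
L^{25/8}/T_1&\asymp A^{25/8}\Delta^{9/16}/T\ll X^{157/168-67/70}.
\end{align*}
Both exponents are negative. Hence Lemmas~\ref{lem:fifth} and~\ref{lem:phase} apply when $X$ is large, and they give
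\[
E(k,h,h')\ll Z(\Gamma(\vartheta,\Delta))\,A^2\Delta\Bigl(\frac T{A^5\Delta^{3/2}}\Bigr)^{1/15}\cL.
\]
By Lemma~\ref{lem:skew}, the sum of $Z(\Gamma(\vartheta,\Delta))$ over $h$ and $h'$ is
\[
\ll H^2+HX^{3/28}\cL^2\ll X^{2/7}.
\]
There are $O(T\Delta/B)$ values of $k$ in \eqref{eq:SigmaDelta}. Using $\Delta\ll X^{1/7}/A$, $T\le X^{1+\delta}$ and $A\le X^{1/3}$, we conclude that
\[
\Sigma_\Delta\ll X^{2/7}T^{17/30}A^{5/3}\Delta^{7/5}\cL\ll X^{2/7+23/30+\delta}A^{4/15}\le X^{8/7-1/630+\delta}.
\]
Since $\delta\le10^{-4}$, summing over $\Delta$ proves \eqref{eq:goal}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $g\in\{\Lambda,\mu\}$, and let $Y$ be large. We first show that
\begin{equation}\label{eq:expsum}
\sum_{1\le h\le Y^{\sigma+\delta/2}}\Bigl|\sum_mg(m)w_h(m/Y)\,\e(hm^\gamma)\Bigr|\ll Y^{1-3\delta}
\end{equation}
for any smooth functions $w_h$ that are supported in $[1/2,3]$ and have $C^3$ norm at most $1$.

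Apply Lemma~\ref{lem:HB} with $z=(3Y)^{1/4}$, and split each variable smoothly by means of $\chi$. On $[Y/2,3Y]$, this writes $g$ as a linear combination, with bounded coefficients, of $O(\log^8Y)$ convolutions $g_1*\cdots*g_r$ with $r\le8$. Here $g_i(n)$ is $\chi(n/N_i)$ times one of $\mu_z(n)$, $1$ and $\log n$, where $N_i\ge1$ and
\[
X=N_1\cdots N_r\asymp Y.
\]
If $N_i>X^{2/7}$, then $N_i>2z$, so a non-zero $g_i$ is of the second or third kind.

By Mellin inversion,
\[
w_h(m/Y)=\int_{\R}\widetilde w_h(t)(m/Y)^{it}\,dt,\qquad\widetilde w_h(t)\ll(1+|t|)^{-3},
\]
uniformly in $h$. So \eqref{eq:expsum} follows if, for all real $t$ and $1\le H\le X^{\sigma+\delta}$,
\begin{equation}\label{eq:multi}
\sum_{h\sim H}\Bigl|\sum_{n_1,\ldots,n_r}\e\bigl(h(n_1\cdots n_r)^\gamma\bigr)\prod_{i=1}^rg_i(n_i)n_i^{it}\Bigr|\ll(1+|t|)X^{1-4\delta+\epsilon}.
\end{equation}

If some subproduct of the $N_i$ lies in $[X^{1/7},X^{2/7}]$, we group the variables accordingly. The resulting coefficients are $O(X^\epsilon)$, and \eqref{eq:multi} follows from Proposition~\ref{prop:known}(ii).

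Suppose that there is no such subproduct. Multiplying one factor at a time, we see that the product of all $N_i<X^{1/7}$ is less than $X^{1/7}$. The other $N_i$ exceed $X^{2/7}$, and their product lies in $(X^{6/7},X]$. So there are one, two or three of them. If there are at most two, the largest exceeds $X^{3/7}$. If there are three, the smallest is at most $X^{1/3}$. In either case, take this $N_i$ as $A$. The function $g_i(a)a^{it}$ is $O((1+|t|)\log X)$ times a regular function. Thus \eqref{eq:multi} follows from Proposition~\ref{prop:known}(i) or Proposition~\ref{prop:new}. This proves \eqref{eq:expsum}.

We now deduce the theorem. Put $\eta=\delta/4$ and $\theta(u)=(u+1)^\gamma-u^\gamma$. Let $\iota$ be the indicator function of the set $\{\lfloor n^c\rfloor:n\ge1\}$. Then
\[
\iota(m)=\lfloor-m^\gamma\rfloor-\lfloor-(m+1)^\gamma\rfloor=\theta(m)+\psi(-(m+1)^\gamma)-\psi(-m^\gamma).
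\]
We claim that, for $Y<Y'\le2Y$,
\begin{equation}\label{eq:dyadic}
\sum_{Y<m\le Y'}g(m)(\iota(m)-\theta(m))\ll Y^{\gamma-\eta+\epsilon}.
\end{equation}

Choose a smooth function $0\le w\le1$ that equals $1$ on $[1,Y'/Y]$, vanishes at distance more than $Y^{-\eta}$ from this interval, and satisfies $w^{(j)}\ll Y^{j\eta}$ for $j\le3$. The sums of $\iota(m)$ and of $\theta(m)$ over an interval of length $Y^{1-\eta}$ in $[Y/2,3Y]$ are $O(Y^{\gamma-\eta})$. So we may replace the condition $Y<m\le Y'$ by the weight $w(m/Y)$.

Apply Lemma~\ref{lem:Vaaler} with $J=Y^{\sigma+\eta}$. By the second derivative test \cite[Theorem~2.2]{GK}, the majorant contributes
\[
\ll\bigl(Y/J+(JY^\gamma)^{1/2}+Y^{1-\gamma/2}\bigr)\log Y\ll Y^{\gamma-\eta+\epsilon}.
\]
The trigonometric polynomial contributes
\[
\ll Y^{-\sigma}\sum_{1\le h\le J}\Bigl|\sum_mg(m)w_h(m/Y)\,\e(hm^\gamma)\Bigr|,\qquad w_h(u)=w(u)\,\frac{\e(h\theta(Yu))-1}{hY^{-\sigma}}.
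\]
On $[1/2,3]$, the function $h\theta(Yu)$ and its first three derivatives are $O(hY^{-\sigma})$, and $hY^{-\sigma}\le Y^\eta$. Hence $w_h$ has $C^3$ norm $O(Y^{3\eta})$. By \eqref{eq:expsum}, this contribution is $O(Y^{\gamma+3\eta-3\delta})$, and \eqref{eq:dyadic} follows.

Finally, $\theta(m)=\gamma m^{\gamma-1}+O(m^{\gamma-2})$, and
\[
\sum_{n\le x}g(\lfloor n^c\rfloor)=\sum_{m\le x^c}g(m)\iota(m)+O(\log x).
\]
Summing \eqref{eq:dyadic} over dyadic intervals gives the formula of Theorem~\ref{thm:main} with error $O(x^{1-c\eta+c\epsilon})$. This is $O(x^{1-\eta})$ when $\epsilon$ is small. \qed

\begin{remark}
The Type~I$'$ sum is no longer what limits the range of $c$, since the last estimate in the proof of Proposition~\ref{prop:new} has the factor $X^{-1/630}$ to spare. At $c=7/6$, however, both parts of Proposition~\ref{prop:known} reach their limits. The critical cases are seven factors of size $X^{1/7}$, and three factors of sizes $X^{1/7}$, $X^{3/7}$ and $X^{3/7}$. To pass $7/6$ by this method, one would need a new estimate in each of these cases.
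\end{remark}

\begin{remark}
The condition $\nu\ne4$ in Lemma~\ref{lem:fifth} cannot be dropped. For $f(x,y)=x^2y^2$ we have $\det\cH_f=-64$. But if $T=L^4$ and $\Gamma=\mathbb Z^2$, every value of the phase is an integer, and there is no cancellation.
\end{remark}

\end{document}
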